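\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\beta_1^{(2)}}
\newcommand{\D}{\mathcal D}
\newcommand{\wG}{\widehat G}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Subgroup mixing in groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

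\begin{abstract}
Let $G$ be a finitely presented group with positive first $\ell^2$-Betti number and no non-trivial finite normal subgroups. We prove that the conjugation action of $G$ on the space of all its infinite index subgroups is topologically $\mu$-mixing for every generating probability measure $\mu$. Indeed, any two finitely generated subgroups of infinite index, placed in random relative position, generate their free product, which again has infinite index. No hyperbolicity, quasi-convexity or separability is assumed. The main ingredient is a finiteness theorem: the cosets of an arbitrary finitely generated subgroup shrink to points in a compactification of $G$ defined by functions of finite energy. We also determine which virtually RFRS groups act topologically transitively on their infinite index subgroups, and show that the mixing theorem fails for finitely generated groups.
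\end{abstract}

\maketitle

\section{Introduction}

The subgroups of a countable group $G$ form a compact subspace $\Sub(G)$ of $2^G$, on which $G$ acts by conjugation. If $G$ is finitely generated, its finite index subgroups are isolated, and the interesting dynamics takes place on the compact invariant set $\Sub_\infty(G)$ of subgroups of infinite index. This paper is concerned with the question of when the action on $\Sub_\infty(G)$ is topologically transitive. We show that, for finitely presented groups, a strong form of transitivity follows from the positivity of one numerical invariant, the first $\ell^2$-Betti number $\bb(G)$.

\subsection{Topological $\mu$-mixing}
Given an action of $G$ on a topological space, write $N(U,V)=\{g\in G\mid g(U)\cap V\neq\emptyset\}$. The action is \emph{topologically transitive} if $N(U,V)\ne\emptyset$ for all non-empty open sets $U,V$. Following Hull, Minasyan and Osin \cite{HMO}, we call it \emph{topologically $\mu$-mixing}, for a probability measure $\mu\in\Prob(G)$, if $\mu^{\ast n}(N(U,V))\to1$ for all such $U,V$. In this case the diagonal actions on all finite powers of the space are topologically transitive \cite[Proposition 1.2]{HMO}. We say that $\mu$ is \emph{generating} if its support generates the group $G$.

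Hull, Minasyan and Osin proved $\mu$-mixing, for suitable $\mu$, on the closure of the set of infinite index convex cocompact subgroups of an acylindrically hyperbolic group with trivial finite radical. Azuelos and Gaboriau \cite{AG} independently obtained transitivity results for hyperbolic groups and groups acting on trees. These theorems apply to the whole of $\Sub_\infty(G)$ when the geometry of every finitely generated subgroup is known in advance, as it is in locally quasi-convex hyperbolic groups, limit groups and groups with infinitely many ends. Hyperbolicity alone is not enough, since an infinite finitely generated normal subgroup of infinite index rules out transitivity \cite[Lemma 3.11 and Example 3.12]{HMO}.

Non-abelian free groups, hyperbolic surface groups, non-abelian limit groups and groups with infinitely many ends all have $\bb>0$, whereas a normal subgroup as above forces $\bb=0$ \cite{Gab}. Our main result shows that this is not a coincidence.

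\begin{thm}\label{main}
Let $G$ be a finitely presented group with $\bb(G)>0$ and no non-trivial finite normal subgroups. Then the conjugation action of $G$ on $\Sub_\infty(G)$ is topologically $\mu$-mixing for every generating measure $\mu\in\Prob(G)$.
\end{thm}

No symmetry or moment condition is imposed on $\mu$. Finite presentability can be weakened: all results stated here for finitely presented groups are proved for the larger class of \emph{$\ell^2$-presented} groups (Definition \ref{def:l2}). This class contains the groups of type $\mathrm{FP}_2(\mathbb Q)$ and the finitely generated groups satisfying the weak Atiyah conjecture.

\begin{cor}\label{cor:def}
If $G$ has a finite presentation with at least two more generators than relators, then the action of $G$ on $\Sub_\infty(G)$ is topologically $\mu$-mixing for every generating measure $\mu$.
\end{cor}

\subsection{Finitely generated subgroups}
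Theorem \ref{main} is deduced from the following combination theorem. As usual, $w_n$ denotes the position at time $n$ of the random walk with step distribution $\mu$. A property holds \emph{asymptotically almost surely} if its probability tends to $1$.

\begin{thm}\label{free}
Let $G$ and $\mu$ be as in Theorem \ref{main}. Let $H,K\leqslant G$ be finitely generated subgroups of infinite index, and let $F\subseteq G$ be finite. Then the following hold asymptotically almost surely.
\begin{enumerate}
\item[(a)] The subgroup $L=\langle H,w_nKw_n^{-1}\rangle$ is the free product $H\ast w_nKw_n^{-1}$ and has infinite index. Moreover, $L\cap F=H\cap F$ and $w_n^{-1}Lw_n\cap F=K\cap F$.
\item[(b)] The subgroup $\langle H,w_n\rangle$ is the free product $H\ast\langle w_n\rangle\cong H\ast\Z$ and has infinite index.
\end{enumerate}
\end{thm}

Results of this type were obtained in \cite{AH,HMO} for convex cocompact and relatively quasi-convex subgroups. Here $H$ and $K$ are arbitrary.

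Recall that a permutation action is \emph{highly transitive} if it is $k$-transitive for every $k$, and that $H$ is \emph{co-amenable} in $G$ if $G/H$ carries an invariant mean.

\begin{cor}\label{cor:sub}
Let $G$ be as in Theorem \ref{main}, and let $H,H_1,\dots,H_k$ be finitely generated subgroups of infinite index.
\begin{enumerate}
\item[(a)] $H$ is not maximal, and $\Sub_\infty(G)$ is the perfect kernel of $\Sub(G)$.
\item[(b)] For all $J$ in a dense $G_\delta$ subset of $\Sub_\infty(G)$, the action of $G$ on $G/J$ is faithful and highly transitive. In particular, $H$ is an intersection of maximal subgroups of infinite index.
\item[(c)] $G\neq H_1H_2\cdots H_k$.
\item[(d)] $H$ is not co-amenable in $G$.
\end{enumerate}
\end{cor}

For subgroup separable groups with $\bb>0$, the perfect kernel was computed in \cite{AG}. Part (c) was proved by Shusterman \cite{Shu} for subgroup separable groups of positive rank gradient. Part (b) extends Dixon's theorem on generic actions of free groups \cite{Dix}; compare also \cite{HO}.

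\subsection{Necessity of the assumptions}
Finite normal subgroups must be excluded by \cite[Lemma 3.11]{HMO}. The condition $\bb>0$ is necessary among virtually RFRS groups in the sense of Agol \cite{Ago}. This class includes all virtually special groups and their subgroups.

\begin{thm}\label{rfrs}
For an infinite, finitely generated, virtually RFRS group $G$, the following are equivalent.
\begin{enumerate}
\item[(a)] The action of $G$ on $\Sub_\infty(G)$ is topologically transitive.
\item[(b)] This action is topologically $\mu$-mixing for every generating measure $\mu$.
\item[(c)] Either $G\cong\Z$, or $\bb(G)>0$ and $G$ has no non-trivial finite normal subgroups.
\end{enumerate}
\end{thm}

Finally, finite generation cannot replace finite presentability in Theorem \ref{main}.

\begin{thm}\label{counter}
There exist a finitely generated group $G$, with $\bb(G)>0$ and no non-trivial finite normal subgroups, and finitely generated subgroups $H,K$ of infinite index such that $\langle H,gKg^{-1}\rangle=G$ for all $g\in G$. In particular, the action of $G$ on $\Sub_\infty(G)$ is not topologically transitive.
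\end{thm}

\subsection{A finiteness theorem}
The following result takes the place of the quasi-convexity assumptions in \cite{AG,HMO}.

\begin{thm}\label{fin}
Every infinite finitely presented group $G$ has a metrizable compactification $\wG$, on which it acts as a convergence group, with the following properties.
\begin{enumerate}
\item[(a)] For every finitely generated subgroup $H\leqslant G$ and every $\e>0$, only finitely many cosets $gH$ have diameter greater than $\e$ in $\wG$.
\item[(b)] If $\bb(G)>0$, then $\wG\setminus G$ is infinite.
\end{enumerate}
\end{thm}

Thus \emph{every} finitely generated subgroup is dynamically quasi-convex in the sense of Bowditch \cite{Bow}. Like the finiteness theorem of Ahlfors \cite{Ahl}, part (a) rests on the fact that a finitely generated group has a finite-dimensional space of cocycles. Here the dimension is that of von Neumann, and the bound is converted into geometric information by a length--area argument.

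The space $\wG$ is a version of the Kuramochi compactification of a network (see \cite{Kas}). Our use of level sets has its origin in Dunwoody's tracks \cite{Dun} and in Gromov's proof of Stallings' theorem by harmonic functions (see \cite{Kap}). The passage from free products to mixing follows \cite{HMO}.

\subsection{Organization of the paper}
Section \ref{sec:back} contains background material. In Section \ref{sec:dip} we study level sets of energy minimizing functions, and in Section \ref{sec:comp} we use them to prove Theorem \ref{fin}. Theorems \ref{main} and \ref{free} are proved in Section \ref{sec:rw}. The corollaries and Theorem \ref{rfrs} are derived in Section \ref{sec:app}, and Theorem \ref{counter} is proved in Section \ref{sec:counter}.

\section{Background}\label{sec:back}

\subsection{Square-summable forms}
Let $G$ be an infinite group with a finite symmetric generating set $S\not\ni1$. Let $X=X(G,S)$ be the simplicial $2$-complex with vertex set $G$, edges $\{x,xs\}$ for $s\in S$, and a triangle on each triple of pairwise adjacent vertices. Every edge lies in at most $|S|$ triangles. The group $G$ acts on $X$ by left multiplication, and it acts freely on the set $E$ of oriented edges $e=(e_-,e_+)$.

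A \emph{form} is a function $\omega\colon E\to\R$ that changes sign when an edge is reversed. It is \emph{closed} if its sum around every triangle is zero. It is \emph{exact} if $\omega=df$ for some $f\colon G\to\R$, where $df(e)=f(e_+)-f(e_-)$. The square-summable forms make up a Hilbert space with the inner product
\[
\langle\omega,\omega'\rangle=\tfrac12\sum_{e\in E}\omega(e)\omega'(e).
\]
Let $\delta_e$ be the unit vector satisfying $\langle\delta_e,\omega\rangle=\omega(e)$ for all $\omega$. Note that $\langle g\omega,\omega'\rangle\to0$ as $g\to\infty$, that is, as $g$ leaves finite subsets of $G$.

Let $\D$ be the closed subspace of exact square-summable forms, and let $\D_0\subseteq\D$ be the closure of $\{df\mid f\text{ is finitely supported}\}$. The number $\bb(G)$ is the von Neumann dimension of $\D\ominus\D_0$. Equivalently, $\bb(G)+1$ is the dimension of the space of cocycles $G\to\ell^2(G)$. We refer to \cite{BV,Luc,PT} for these facts and for the basic properties of the dimension.

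\begin{defn}\label{def:l2}
A group $G$ is \emph{$\ell^2$-presented} if it has a finite symmetric generating set $S\not\ni 1$ such that every closed square-summable form on $X(G,S)$ is exact.
\end{defn}

We say that $G$ satisfies the \emph{weak Atiyah conjecture} if there is an integer $m\ge1$ such that, for every finite matrix over $\Z G$, the kernel of the associated operator between powers of $\ell^2(G)$ has dimension in $\frac1m\Z$. The next lemma has a counterpart for the property $\mathrm{FP}_2(\ell^2)$ studied in \cite{JKS}.

\begin{lem}\label{lem:l2}
Let $G$ be an infinite finitely generated group. If $G$ is finitely presented, or of type $\mathrm{FP}_2(\mathbb Q)$, or satisfies the weak Atiyah conjecture, then $G$ is $\ell^2$-presented.
\end{lem}

\begin{proof}
Fix a Cayley graph $\Gamma$ of $G$ with respect to a finite generating set. Let $Z_R$ be the space of square-summable forms on $\Gamma$ whose sum along every closed path of length at most $R$ is zero. These spaces decrease, and their intersection consists of exact forms.

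We claim that some $Z_R$ consists of exact forms. In the first two cases, the rational cycle space of $\Gamma$ is spanned by cycles of bounded length, and the claim follows. In the third case, each $Z_R$ is the kernel of a finite matrix over $\Z G$. Hence the dimensions of the spaces $Z_R$, and therefore the spaces themselves, stabilize.

Let $S$ be the set of non-trivial elements of length at most $R$, and let $\omega$ be a closed square-summable form on $X(G,S)$. The vertices of a path of length at most $R$ in $\Gamma$ are pairwise equal or adjacent in $X(G,S)$. So the sum of $\omega$ along such a path from $x$ to $y$ equals $\omega(x,y)$, which is read as $0$ if $x=y$. It follows that $\omega|_\Gamma\in Z_R$. Thus $\omega|_\Gamma=df$ for some $f$, and then $\omega=df$ on all edges of $X(G,S)$.
\end{proof}

\subsection{Convergence actions}
An action of $G$ on a compact metrizable space $M$ is a \emph{convergence action} if every sequence of distinct elements of $G$ has a subsequence $(g_n)$ for which there are $a,r\in M$ with $g_n\to a$ uniformly on compact subsets of $M\setminus\{r\}$. The points $a$ that arise in this way form the \emph{limit set}. We use one standard fact.

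\begin{lem}[\cite{Tuk}; see also \cite{Bow}]\label{lem:tukia}
If the limit set of a convergence action has more than two points, then it has no isolated points and is the closure of the orbit of each of its points.
\end{lem}

\section{Dipoles and their level sets}\label{sec:dip}

In this section and the next, $G$ is an infinite $\ell^2$-presented group, and $X=X(G,S)$ is as in Definition \ref{def:l2}.

Let $\Pi$ be the orthogonal projection onto $\D$. The \emph{dipole} at $e\in E$ is the function $f_e\colon G\to\R$ defined by $df_e=\Pi\delta_e$ and $f_e(e_-)=0$. It is the potential of the free unit current across $e$, see \cite[Chapter 9]{LP}. We have
\begin{equation}\label{eq:rep}
\langle df_e,\omega\rangle=\omega(e)\qquad\text{for all }\omega\in\D.
\end{equation}
In particular, $f_e(e_+)=\|df_e\|^2\le1$, and the forms $df_e$ span a dense subspace of $\D$. Also $f_{ge}=f_e\circ g^{-1}$, and reversing $e$ replaces $f_e$ with $f_e(e_+)-f_e$.

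Call a form $\omega$ \emph{subordinate} to $\omega'$ if $\omega(\epsilon)$ lies between $0$ and $\omega'(\epsilon)$ for every edge $\epsilon$.

\begin{lem}\label{lem:sub}
If a closed form $\omega$ is subordinate to $df_e$ and $\omega(e)=0$, then $\omega=0$.
\end{lem}

\begin{proof}
The form $\omega$ is square-summable, so $\omega\in\D$. By \eqref{eq:rep}, we have $\|\omega\|^2\le\langle df_e,\omega\rangle=\omega(e)=0$.
\end{proof}

For a closed interval $I$, let $c_I\colon\R\to I$ be the nearest point projection. The function $s\mapsto s-c_I(s)$ is non-decreasing and $1$-Lipschitz, so $d(f-c_I\circ f)$ is subordinate to $df$ for every $f$. Applying Lemma \ref{lem:sub} with $f=f_e$ and $I=[0,f_e(e_+)]$, we obtain
\begin{equation}\label{eq:range}
0\le f_e\le f_e(e_+)\le1.
\end{equation}

We extend every function on $G$ affinely over the simplices of $X$. For $t\notin f(G)$, the level set $W_t(f)=f^{-1}(t)\subseteq X$ is a graph. Its vertices lie in the interiors of edges of $X$, and it meets each triangle in a segment or not at all.

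\begin{lem}\label{lem:conn}
For every $e\in E$ and almost every $t\in(0,f_e(e_+))$, the graph $W_t(f_e)$ is connected and meets $e$.
\end{lem}

\begin{proof}
Write $f=f_e$. For $t\in(0,f(e_+))\setminus f(G)$, the graph $W_t(f)$ meets $e$ in exactly one point. Let $W_t'$ be the union of the components not containing this point. For an edge $(x,y)$ with $f(x)\le f(y)$, let $\omega(x,y)=-\omega(y,x)$ be the Lebesgue measure of the set of $t$ such that $W_t'$ meets this edge. The set is measurable, because the values of $t$ for which a given finite chain of triangles joins $(x,y)$ to $e$ within $W_t(f)$ form an interval, up to a countable set.

The form $\omega$ is subordinate to $df$, and $\omega(e)=0$. Consider a triangle with vertices $x,y,z$ such that $f(x)\le f(y)\le f(z)$. A segment of $W_t(f)$ in this triangle joins $(x,z)$ to exactly one of $(x,y)$ and $(y,z)$. Hence $\omega(x,z)=\omega(x,y)+\omega(y,z)$, so $\omega$ is closed. By Lemma \ref{lem:sub}, $\omega=0$. Since $E$ is countable, $W_t'$ is empty for almost all $t$.
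\end{proof}

The following maximum principle requires no information about $f_e$ at infinity.

\begin{lem}\label{lem:max}
Let $f\colon G\to\R$ and $t\notin f(G)$. Suppose that $f>t$ at both endpoints of an edge $e$, and that $f(x)<t$ for some $x\in G$. Then $f_e(x)$ belongs to the smallest closed interval $I$ containing $f_e(W_t(f))$.
\end{lem}

\begin{proof}
Define $u\colon G\to\R$ by $u=f_e-c_I\circ f_e$ on $\{f<t\}$ and $u=0$ on $\{f>t\}$. Then $du(e)=0$. We check that $du$ is subordinate to $df_e$. This is clear on edges that do not meet $W_t(f)$. If $f(y)<t<f(z)$ for an edge $(y,z)$, then some point $p$ of this edge lies in $W_t(f)$, so $f_e(p)\in I$. Therefore $c_I(f_e(y))$ lies between $f_e(y)$ and $f_e(p)$, and hence between $f_e(y)$ and $f_e(z)$. Thus $du(y,z)=c_I(f_e(y))-f_e(y)$ lies between $0$ and $df_e(y,z)$. By Lemma \ref{lem:sub}, $u$ is constant, so $u=0$.
\end{proof}

For functions $f,u\colon G\to\R$, let $\Var(u,W_t(f))$ be the sum of $|u(p)-u(q)|$ over all segments $[p,q]$ in which $W_t(f)$ meets a triangle. If $W_t(f)$ is connected, this sum bounds the oscillation of $u$ on $W_t(f)$. Put
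\[
A(f,u)=\int_\R\Var(u,W_t(f))\,dt.
\]

\begin{lem}\label{lem:area}
Suppose that $df,du\in\D$. Then
\begin{enumerate}
\item[(a)] $A(f,u)=A(f,f-u)$;
\item[(b)] $A(f,u)\le|S|\,\|df\|\,\|du\|$;
\item[(c)] $A(f,u\circ g)\to0$ as $g\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
By Fubini's theorem, the contribution of a triangle $\sigma$ to $A(f,u)$ is the area of its image under $(f,u)\colon\sigma\to\R^2$. This area equals
\[
\tfrac12\,\bigl|df(e_1)\,du(e_2)-df(e_2)\,du(e_1)\bigr|,
\]
where $e_1,e_2$ are two sides of $\sigma$. This gives (a).

Let $\|\omega\|_\sigma^2$ be the sum of the squares of the values of $\omega$ on the three sides of $\sigma$. Then $\sum_\sigma\|\omega\|_\sigma^2\le|S|\,\|\omega\|^2$ and
\[
A(f,u\circ g)\le\sum_\sigma\|df\|_\sigma\,\|du\|_{g\sigma}.
\]
Part (b) follows from the Cauchy--Schwarz inequality. For (c), approximate the square-summable functions $\sigma\mapsto\|df\|_\sigma$ and $\sigma\mapsto\|du\|_\sigma$ by finitely supported ones, and note that only finitely many $g$ take one given triangle to another.
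\end{proof}

\section{The compactification}\label{sec:comp}

\subsection{The convergence property}
By \eqref{eq:range}, the rule $x\mapsto(f_e(x))_{e\in E}$ defines a map $G\to[0,1]^E$. This map is equivariant when $G$ acts on $[0,1]^E$ by permuting the coordinates. Let $\wG$ be the closure of its image.

The indicator function of a vertex $z$ has differential $\sum_{e_+=z}\delta_e$. This form lies in $\D$, so it equals $\sum_{e_+=z}df_e$. Hence the indicator function extends continuously to $\wG$. We may therefore identify $G$ with a dense set of isolated points of $\wG$, and we put $\partial=\wG\setminus G$. Each $f_e$ extends to $\wG$ as a coordinate function. We enumerate $E=\{e_1,e_2,\dots\}$ and use the metric
\[
\dist(\xi,\xi')=\sum_i2^{-i}|f_{e_i}(\xi)-f_{e_i}(\xi')|.
\]
Since the forms $df_e$ vanish at infinity,
\begin{equation}\label{eq:right}
g_n\to a\in\partial\quad\text{implies}\quad g_nx\to a\text{ for every }x\in G.
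\end{equation}
For $H\leqslant G$, let $\Lambda H=\overline H\cap\partial$. By \eqref{eq:right}, we have $\Lambda(gHg^{-1})=g\Lambda H$ for all $g\in G$, and $\Lambda H=\partial$ whenever $H$ has finite index.

\begin{prop}\label{prop:conv}
Suppose that $g_n\in G$, $g_n\to a\in\partial$ and $g_n^{-1}\to r\in\partial$. Then $g_n\to a$ uniformly on compact subsets of $\wG\setminus\{r\}$.
\end{prop}

\begin{proof}
It suffices to show that $g_nx_n\to a$ whenever $x_n\in\wG$ and $x_n\to\xi\neq r$. Since $G$ is dense and each $g_n$ is continuous, we may assume that $x_n\in G$. Choose an edge $e$ and numbers $t_0,t_1$ such that $f=f_e$ satisfies
\[
f(\xi)<t_0<t_1<f(r).
\]
Fix an arbitrary $\epsilon\in E$, and put $u_n=f_\epsilon\circ g_n$. This is the dipole at $g_n^{-1}\epsilon$. For large $n$ we have $f(x_n)<t_0$ and, by \eqref{eq:right}, $f>t_1$ at both endpoints of $g_n^{-1}\epsilon$.

By \eqref{eq:range} and Lemma \ref{lem:conn}, we can choose $s_n\in(t_0,t_1)\setminus f(G)$ such that $W_n=W_{s_n}(f)$ is connected, meets $e$ at a point $p_n$, and satisfies
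\[
\Var(u_n,W_n)\le\frac{A(f,u_n)}{t_1-t_0}.
\]
The right-hand side tends to $0$ by Lemma \ref{lem:area}(c). Lemma \ref{lem:max} now gives $|u_n(x_n)-u_n(p_n)|\to0$. The number $u_n(p_n)$ lies between $f_\epsilon(g_ne_-)$ and $f_\epsilon(g_ne_+)$, both of which tend to $f_\epsilon(a)$. Hence $f_\epsilon(g_nx_n)=u_n(x_n)\to f_\epsilon(a)$. As $\epsilon$ was arbitrary, $g_nx_n\to a$.
\end{proof}

Thus the actions of $G$ on $\wG$ and, provided $\partial$ has at least three points, on $\partial$ are convergence actions with limit set $\partial$.

\begin{lem}\label{lem:nonel}
Suppose that $\bb(G)>0$. Then $\partial$ is infinite and contains neither isolated points nor finite orbits. If, in addition, $G$ has no non-trivial finite normal subgroups, then every non-trivial conjugacy class of $G$ is infinite.
\end{lem}

\begin{proof}
Let $f$ be a linear combination of dipoles that is constant on $\partial$. After subtracting a constant, $f$ tends to $0$ at infinity. The functions $f-c_{[-\e,\e]}\circ f$ are then finitely supported, and their differentials converge to $df$ as $\e\to0$ by dominated convergence. So $df\in\D_0$.

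If $\partial$ were finite, it would follow that $\D\ominus\D_0$ is finite-dimensional. A finite-dimensional invariant subspace must be zero, since $\langle g\omega,\omega'\rangle\to0$ as $g\to\infty$. This contradicts $\bb(G)>0$. Hence $\partial$ is infinite, and Lemma \ref{lem:tukia} gives the first claim.

By Proposition \ref{prop:conv}, the kernel of the action on $\partial$ is finite. If $h$ has a finite conjugacy class, then every $a\in\partial$ is a limit of elements $g_n$ commuting with $h$. Thus $ha=\lim hg_n=\lim g_nh=a$, so $h$ belongs to this kernel.
\end{proof}

\begin{rem}
By a theorem of Sun \cite{Sun}, it follows that $G$ is acylindrically hyperbolic when $\bb(G)>0$. We do not use this. By itself it gives no control over arbitrary finitely generated subgroups, as the examples in \cite[Example 3.12]{HMO} show.
\end{rem}

\subsection{The finiteness theorem}
For $B\subseteq G$, write $\osc_Bf=\sup_Bf-\inf_Bf$. If $H\leqslant G$, then $\osc_Hf_e$ depends only on the $H$-orbit of $e$.

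\begin{thm}\label{thm:l4}
Let $H\leqslant G$, and let $Y$ be a connected $H$-invariant subgraph of $X$ that contains $H$ and has $N<\infty$ orbits of oriented edges. Then
\[
\sum_{e\in H\backslash E}(\osc_Hf_e)^4\le16(|S|+1)^2N.
\]
\end{thm}

\begin{proof}
Let $\mathcal V\subseteq\D$ be the closed span of the forms $df_\epsilon$, where $\epsilon$ runs over the edges of $Y$. Let $Q$ be the orthogonal projection onto $\mathcal V$. We first show that
\begin{equation}\label{eq:trace}
\sum_{e\in H\backslash E}\|Q\delta_e\|^2\le N.
\end{equation}
Let $\Pi_Y$ be the orthogonal projection onto the forms supported on $Y$. The operator $\Pi\,\Pi_Y$ commutes with $H$, and the closure of its image is $\mathcal V$. So the partial isometry $\Theta$ in its polar decomposition commutes with $H$, satisfies $\Theta\Theta^*=Q$, and kills $\delta_\epsilon$ for every edge $\epsilon$ outside $Y$. Since $H$ acts freely on $E$, we obtain
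\begin{align*}
\sum_{e\in H\backslash E}\|\Theta^*\delta_e\|^2
&=\tfrac12\sum_{e\in H\backslash E}\ \sum_{\epsilon\in E}\langle\delta_e,\Theta\delta_\epsilon\rangle^2\\
&=\tfrac12\sum_{\epsilon\in H\backslash E}\ \sum_{e\in E}\langle\delta_e,\Theta\delta_\epsilon\rangle^2
=\sum_{\epsilon\in H\backslash E}\|\Theta\delta_\epsilon\|^2\le N.
\end{align*}
This proves \eqref{eq:trace}.

Now fix $e\in E$, and put $\eta=\|Q\delta_e\|$ and $\ell=\osc_Hf_e\le1$. Write $Q\,df_e=Q\delta_e=dv$, where $v(e_-)=0$. Then $|v|\le\eta$ along the edge $e$. Let $u=f_e-v$. The form $du$ is orthogonal to $\mathcal V$, so it vanishes on $Y$ by \eqref{eq:rep}. As $Y$ is connected, $u$ takes a constant value $c$ on $Y$.

Let $J=(\inf_Hf_e,\sup_Hf_e)$. For $t\in J\setminus f_e(G)$, the graph $W_t(f_e)$ meets $Y$, because $Y$ is connected and has vertices on both sides of the level $t$. For almost all $t\in J$, this graph is also connected and meets $e$ at a point $p$, where $u(p)=t-v(p)$. Therefore
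\[
\Var(u,W_t(f_e))\ge|t-c|-\eta.
\]
Integrating over $J$ and using Lemma \ref{lem:area}(a,b), we get
\[
\frac{\ell^2}4-\eta\ell\le A(f_e,u)=A(f_e,v)\le|S|\eta.
\]
Hence $\ell^2\le4(|S|+1)\eta$. It remains to square this inequality and apply \eqref{eq:trace}.
\end{proof}

\begin{cor}\label{cor:small}
If $H\leqslant G$ is finitely generated, then for every $\e>0$ only finitely many cosets $gH$ have diameter greater than $\e$ in $\wG$.
\end{cor}

\begin{proof}
Join $1$ to each of finitely many generators of $H$ by a path. The union $Y$ of the $H$-translates of these paths satisfies the assumptions of Theorem \ref{thm:l4}. For a fixed edge $e$, we have $\osc_{gH}f_e=\osc_Hf_{g^{-1}e}$, and distinct cosets $gH$ give distinct orbits $Hg^{-1}e$. Hence $\osc_{gH}f_e\to0$ as $gH$ leaves finite subsets of $G/H$. The claim now follows from the definition of the metric.
\end{proof}

Proposition \ref{prop:conv}, Lemma \ref{lem:nonel} and Corollary \ref{cor:small}, together with Lemma \ref{lem:l2}, prove Theorem \ref{fin}.

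\section{Random walks and $\mu$-mixing}\label{sec:rw}

In this section, $G$ is an $\ell^2$-presented group with $\bb(G)>0$ and no non-trivial finite normal subgroups, and $\mu\in\Prob(G)$ is generating.

\subsection{Generic sequences}
By compactness, $\partial$ carries a $\mu$-stationary probability measure, that is, a measure $\nu$ satisfying $\nu=\sum_g\mu(g)\,g\nu$.

\begin{lem}\label{lem:null}
Every $\mu$-stationary probability measure $\nu$ on $\partial$ is non-atomic. Moreover, $\nu(\Lambda H)=0$ for every finitely generated subgroup $H$ of infinite index, and $\nu(\Fix_\partial(h))=0$ for every $h\in G\setminus\{1\}$.
\end{lem}

\begin{proof}
Let $I$ be a $G$-set without finite orbits, and let $(Z_i)_{i\in I}$ be closed subsets of $\partial$ with $gZ_i=Z_{gi}$. Suppose that, for every $\e>0$, only finitely many $i$ satisfy $\nu(Z_i)>\e$. We claim that all $Z_i$ are null. Otherwise $\nu(Z_i)$ attains a positive maximum on a finite set $I_0$. Since $\nu(Z_i)=\sum_g\mu(g)\nu(Z_{g^{-1}i})$, we have $g^{-1}I_0=I_0$ for all $g$ in the support of $\mu$. So $I_0$ is $G$-invariant, which is a contradiction.

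We apply this three times. First take $I=\partial$ and $Z_\xi=\{\xi\}$. By Lemma \ref{lem:nonel}, we conclude that $\nu$ is non-atomic. Consequently, the measure of a set tends to $0$ uniformly with its diameter.

Next take $I=G/H$ and $Z_{gH}=g\Lambda H$. The required decay follows from Corollary \ref{cor:small}.

Finally, let $I$ be the conjugacy class of $h$, which is infinite by Lemma \ref{lem:nonel}, and let $Z_c=\Fix_\partial(c)$. Any sequence of distinct elements of $I$ has a subsequence with $c_n\to a$ and $c_n^{-1}\to r$. By Proposition \ref{prop:conv}, the sets $Z_{c_n}$ eventually lie in any given neighborhood of $\{a,r\}$. Hence $\nu(Z_{c_n})\to0$.
\end{proof}

\begin{defn}
A pair $(a,r)\in\partial\times\partial$ is \emph{generic} if $a$ and $r$ have trivial stabilizers in $G$, lie in distinct $G$-orbits, and do not belong to $\Lambda H$ for any finitely generated subgroup $H$ of infinite index. A sequence $(g_n)$ in $G$ is \emph{generic} if $(g_n,g_n^{-1})$ converges to a generic pair.
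\end{defn}

\begin{lem}\label{lem:generic}
Generic sequences exist. If a subset $B\subseteq G$ contains all but finitely many terms of every generic sequence, then $\mu^{\ast n}(B)\to1$.
\end{lem}

\begin{proof}
Write $w_n=s_1\cdots s_n$, where the $s_i$ are independent with law $\mu$. We first show, by Furstenberg's argument \cite{Fur}, that $w_n$ converges almost surely to a point of $\partial$ with law $\nu$.

By the martingale convergence theorem, the measures $w_n\nu$ converge weakly almost surely, and the expectation of the limit is $\nu$. The support of $\mu$ generates an infinite semigroup, so the walk almost surely leaves every finite set. Hence some subsequence of $(w_n)$ converges to a point $a\in\partial$. As $\nu$ is non-atomic, Proposition \ref{prop:conv} shows that $\lim w_n\nu$ is the Dirac measure at $a$. For the same reason, $(w_n)$ has no other accumulation point in $\partial$. It has none in $G$, since every translate of $\nu$ is non-atomic. Thus $w_n\to a$, and $a$ has law $\nu$.

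The same applies to the reflected measure $\check\mu(g)=\mu(g^{-1})$, with a stationary measure $\check\nu$. Put $m=\lfloor n/2\rfloor$ and $w_n'=s_n^{-1}\cdots s_{m+1}^{-1}$. The distances $\dist(w_n,w_m)$ and $\dist(w_n^{-1},w_n')$ tend to $0$ in probability, and $w_m$ is independent of $w_n'$. Therefore the law of $(w_n,w_n^{-1})$ converges weakly to $\nu\times\check\nu$.

The group $G$ has countably many elements and countably many finitely generated subgroups. So, by Lemma \ref{lem:null}, almost every pair is generic with respect to $\nu\times\check\nu$. In particular, some generic pair lies in the closure of $\{(g,g^{-1})\mid g\in G\}$, and generic sequences exist. The closure of $\{(g,g^{-1})\mid g\notin B\}$ contains no generic pair, so it is a closed null set. The portmanteau theorem gives $\mu^{\ast n}(G\setminus B)\to0$.
\end{proof}

\subsection{Free products}
We use the following form of Klein's combination theorem.

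\begin{lem}\label{lem:klein}
Let $H\leqslant G$, let $F\subseteq G$ be finite, and let $\Sigma\subseteq\partial\setminus\Lambda H$ be a non-empty finite set such that $h\Sigma\cap\Sigma=\emptyset$ for all $h\in H\setminus\{1\}$. Then $\Sigma$ has a neighborhood $U$ in $\wG$ with the following properties.
\begin{enumerate}
\item[(a)] $1\notin U$, and $hU\cap U=\emptyset$ for all $h\in H\setminus\{1\}$.
\item[(b)] Suppose that $T\leqslant G$ satisfies $t(\wG\setminus U)\subseteq U$ for all $t\in T\setminus\{1\}$. Then $L=\langle H,T\rangle$ is the free product $H\ast T$, has infinite index, and satisfies $L\cap F=H\cap F$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $1\in F$. Suppose that every neighborhood of $\Sigma$ meets its translate by some non-trivial element of $H$. Then there are $h_n\in H\setminus\{1\}$ and $x_n\to p\in\Sigma$ such that $h_nx_n\to p'\in\Sigma$. The sequence $(h_n)$ has no constant subsequence, by the assumption on $\Sigma$. So we may assume that $h_n\to a$ and $h_n^{-1}\to r$, where $a,r\in\Lambda H$. Since $p\ne r$, Proposition \ref{prop:conv} gives $p'=a\in\Lambda H$, a contradiction.

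By \eqref{eq:right}, the closure of $HF$ is $HF\cup\Lambda H$, which misses $\Sigma$. Thus $\Sigma$ has an open neighborhood $U'$ that is disjoint from $HF$ and from all $hU'$ with $h\in H\setminus\{1\}$. As $\partial$ has no isolated points, there is a point $q\in(U'\cap\partial)\setminus\Sigma$. Let $U\subseteq U'$ be a closed neighborhood of $\Sigma$ not containing $q$. Then (a) holds.

Let $T$ be as in (b). Consider a product $l=h_0t_1h_1\cdots t_mh_m$, where $m\ge1$, $t_i\in T\setminus\{1\}$, $h_i\in H$, and $h_1,\dots,h_{m-1}\neq1$. Apply it, letter by letter, to the point $1\in\wG$. We have $h_m\notin U$, each $t_i$ maps $\wG\setminus U$ into $U$, and each of $h_1,\dots,h_{m-1}$ maps $U$ into $\wG\setminus U$. Hence $l\in h_0U$. Since $HU\cap F=\emptyset$, we get $l\notin F$, and in particular $l\neq1$. It follows that $L=H\ast T$, $L\cap F=H\cap F$ and $L\subseteq H\cup HU$.

Finally, the open neighborhood $U'\setminus U$ of $q$ is disjoint from $H\cup HU$. So $q\notin\Lambda L$, and $L$ has infinite index.
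\end{proof}

\begin{prop}\label{prop:free}
Let $H,K\leqslant G$ be finitely generated subgroups of infinite index, let $F\subseteq G$ be finite, and let $(g_n)$ be a generic sequence.
\begin{enumerate}
\item[(a)] For all large $n$, the subgroup $L=\langle H,g_nKg_n^{-1}\rangle$ is the free product $H\ast g_nKg_n^{-1}$ and has infinite index. Moreover, $L\cap F=H\cap F$ and $g_n^{-1}Lg_n\cap F=K\cap F$.
\item[(b)] Let $x_1,\dots,x_k$ represent distinct cosets in $G/H$, and likewise $y_1,\dots,y_k$. For all large $n$, the elements $t_i=y_i^{-1}g_nx_i$ freely generate a subgroup $T$. Moreover, $L=\langle H,T\rangle$ is the free product $H\ast T$, has infinite index, and satisfies $L\cap F=H\cap F$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(a,r)=\lim(g_n,g_n^{-1})$.

(a) Lemma \ref{lem:klein} provides a neighborhood $U$ of $a$ for the subgroup $H$, and a neighborhood $V$ of $r$ for the subgroup $K$. For large $n$, the element $g=g_n$ satisfies $g(\wG\setminus V)\subseteq U$ by Proposition \ref{prop:conv}. Equivalently, $g^{-1}(\wG\setminus U)\subseteq V$. For $k\in K\setminus\{1\}$, we have
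\[
gkg^{-1}(\wG\setminus U)\subseteq gkV\subseteq g(\wG\setminus V)\subseteq U.
\]
Symmetrically, $g^{-1}hg(\wG\setminus V)\subseteq V$ for $h\in H\setminus\{1\}$. Now apply Lemma \ref{lem:klein}(b) to the pairs $(H,gKg^{-1})$ and $(K,g^{-1}Hg)$.

(b) As $n\to\infty$, we have $t_i\to a_i=y_i^{-1}a$ and $t_i^{-1}\to r_i=x_i^{-1}r$. None of these points lies in $\Lambda H$, because $a$ and $r$ avoid the limit sets of all conjugates of $H$. If $ha_i=a_j$ for some $h\in H$, then $y_jh=y_i$, since $a$ has trivial stabilizer. This forces $i=j$ and $h=1$. The same holds for the points $r_i$, and no $a_i$ is in the $G$-orbit of any $r_j$.

Thus the $2k$ points $a_i,r_i$ are distinct and form a set $\Sigma$ to which Lemma \ref{lem:klein} applies. Let $U$ be the resulting neighborhood, and choose pairwise disjoint neighborhoods $A_i,R_i\subseteq U$ of the points $a_i,r_i$. For large $n$,
\[
t_i(\wG\setminus R_i)\subseteq A_i\qquad\text{and}\qquad t_i^{-1}(\wG\setminus A_i)\subseteq R_i.
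\]
So every non-empty reduced word in $t_1,\dots,t_k$ maps $\wG\setminus U$ into $U$. As $1\notin U$, these elements generate $T$ freely, and Lemma \ref{lem:klein}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Combine Lemma \ref{lem:generic} with Proposition \ref{prop:free}, taking $k=1$ and $x_1=y_1=1$ in part (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U,V\subseteq\Sub_\infty(G)$ be non-empty open sets. Every subgroup is the limit of its finitely generated subgroups, so there are finitely generated $K\in U$ and $H\in V$. Choose a finite set $F$ such that a subgroup $J\in\Sub_\infty(G)$ lies in $U$ whenever $J\cap F=K\cap F$, and lies in $V$ whenever $J\cap F=H\cap F$. By Theorem \ref{free}(a), the subgroup $L=\langle H,w_nKw_n^{-1}\rangle$ satisfies $w_n^{-1}Lw_n\in U$ and $L\in V$ asymptotically almost surely. In that event, $w_n\in N(U,V)$.
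\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:def}]
Let $M$ be the image of a central projection of the group algebra of $G$ acting on $\ell^2(G)$. If $G$ has $n$ generators and $m\le n-2$ relators, then the cocycles $G\to M$ form the kernel of a morphism $M^n\to M^m$. So they have dimension at least $2\dim M$. Taking $M=\ell^2(G)$ gives $\bb(G)\ge1$.

Suppose that $N\ne\{1\}$ is a finite normal subgroup, and let $M\neq0$ be the orthogonal complement of the $N$-invariant vectors. Modulo a coboundary, any cocycle $G\to M$ vanishes on $N$. It then takes $N$-invariant values, and so is zero. Hence the cocycles have dimension at most $\dim M$, a contradiction. Thus Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
(a) By Proposition \ref{prop:free}(b), every neighborhood of $H$ contains an infinite index subgroup properly containing $H$. Finitely generated subgroups are dense in $\Sub_\infty(G)$, so this closed set has no isolated points. Its complement consists of isolated points.

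(b) Given tuples $x,y\in G^k$, let $O_{x,y}$ be the set of $J\in\Sub_\infty(G)$ for which one of the following holds:
\begin{itemize}
\item two of the cosets $x_iJ$ coincide, or two of the cosets $y_iJ$ coincide;
\item there is $g\in G$ such that $gx_iJ=y_iJ$ for all $i$.
\end{itemize}
This set is open, and it is dense by Proposition \ref{prop:free}(b). For $z\in G\setminus\{1\}$, the set of $J\in\Sub_\infty(G)$ such that $z$ acts non-trivially on $G/J$ is open, invariant and non-empty. So it is dense by Theorem \ref{main}. The first claim now follows from Baire's theorem.

Point stabilizers of $2$-transitive actions are maximal. For each $z\notin H$, the non-empty open set $\{J\in\Sub_\infty(G)\mid H\leqslant J,\ z\notin J\}$ therefore contains a maximal subgroup. This gives the second claim.

(c) Suppose that $z_n=h_{1,n}\cdots h_{k,n}$ converges to $a\in\partial$, where $h_{i,n}\in H_i$. Put $p_{i,n}=h_{1,n}\cdots h_{i,n}$ and $p_{0,n}=1$. The coset $C_{i,n}=p_{i-1,n}H_i$ contains both $p_{i-1,n}$ and $p_{i,n}$. After passing to a subsequence, each sequence $(C_{i,n})_n$ is either constant or injective, and the first one is constant. Let $i$ be the largest index for which it is constant, say equal to $cH_i$. By Corollary \ref{cor:small}, $\dist(p_{i,n},z_n)\to0$, so $a\in c\Lambda H_i=\Lambda(cH_ic^{-1})$. Hence a generic sequence has only finitely many terms in $H_1\cdots H_k$.

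(d) Suppose that $m$ is an invariant mean on $G/H$. It vanishes on functions tending to $0$ at infinity. Choose a section $s\colon G/H\to G$, and define a probability measure $\lambda$ on $\wG$ by $\lambda(\varphi)=m(\varphi\circ s)$ for $\varphi\in C(\wG)$. For fixed $g$, Corollary \ref{cor:small} gives $\dist(gs(c),s(gc))\to0$ as $c\to\infty$ in $G/H$. So $\lambda$ is invariant. It is therefore supported on $\partial$, and it is non-atomic by Lemma \ref{lem:null}. But then Proposition \ref{prop:conv} shows that some translates of $\lambda$ converge to a Dirac measure, which contradicts invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rfrs}]
Clearly (b) implies (a). Assume (c). If $G\cong\Z$, then $\Sub_\infty(G)$ is a point. Otherwise, note that RFRS groups are locally indicable, so kernels of matrices over their group rings have integral dimension \cite{JL}. Thus $G$ satisfies the weak Atiyah conjecture, with $m$ equal to the index of an RFRS subgroup. By Lemma \ref{lem:l2}, the results of Section \ref{sec:rw} apply, and (b) follows.

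Assume (a). By \cite[Lemma 3.11]{HMO}, $G$ has no non-trivial finite normal subgroups. Suppose that $\bb(G)=0$. By Kielak's theorem \cite[Theorem 5.3]{Kie}, a finite index subgroup of $G$ maps onto $\Z$ with finitely generated kernel $N$. If $N=\{1\}$, then $G$ is virtually cyclic, so $G\cong\Z$ by \cite[Corollary 3.14]{HMO}.

If $N\neq\{1\}$, pick a non-trivial element in each of the finitely many conjugates of $N$. Let $U$ be the set of infinite index subgroups containing $N$, and let $V$ be the set of those containing none of the chosen elements. These sets are open and non-empty, and no conjugate of a member of $U$ lies in $V$. This contradicts (a).
\end{proof}

We do not know whether the necessity of $\bb>0$ extends to all hyperbolic groups.

\begin{ques}
Let $G$ be a non-elementary hyperbolic group acting topologically transitively on $\Sub_\infty(G)$. Is $\bb(G)>0$?
\end{ques}

\section{A finitely generated counterexample}\label{sec:counter}

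Adding a relator $u^N$, where $u$ has order $N$ in the quotient, removes at most $1/N$ from the dimension of the space of cocycles; see \cite{PT,OT}. Likewise, a relator commuting with a finite subgroup $A$ that survives in the quotient removes at most $1/|A|$. We combine these two kinds of relators, using the fact that two involutions whose product has odd order are conjugate in the subgroup they generate.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $C$ be a finitely generated group containing every finite group. For example, take the group of permutations of $\Z$ generated by the shift and the transposition $(0\ 1)$. Let $x$ and $t$ generate infinite cyclic groups, and put
\[
K=C\times\langle x\rangle,\qquad H=C\ast\langle t\rangle,\qquad G_0=K\ast\langle t\rangle.
\]
Let $\pi\colon G_0\to H$ be the retraction killing $x$, and let $\chi\colon G_0\to\Z$ be the exponent sum of $x$. Enumerate $\ker\pi=\{z_1,z_2,\dots\}$.

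\smallskip\noindent\emph{The relators.}
For each $i$, choose $n=n_i\ge1$ and an odd integer $N=N_i\ge3$ such that
\begin{equation}\label{eq:cost}
\frac{n_i}{N_i}+2^{-n_i}\le2^{-i-1}.
\end{equation}
Choose in $C$ a direct product of $n$ dihedral groups of order $2N$. Let its $j$th factor be generated by a reflection $s_j$ and a rotation $c_j$ of order $N$. Put $A_i=\langle s_1,\dots,s_n\rangle$ and $m=(N+1)/2$. Starting from $v_1=z_i$, define
\[
u_j=(c_js_j)(v_js_jv_j^{-1}),\qquad v_{j+1}=c_j^{-m}u_j^mv_j\qquad(1\le j\le n),
\]
and let $r_i=[v_{n+1},x]$. Let $G'$ be the quotient of $G_0$ by the relators $u_1^N,\dots,u_n^N$ for all $i$. Let $G$ be the quotient of $G'$ by all the $r_i$.

By induction, $\pi(v_j)=1$ and $\pi(u_j)=c_j$. Also $\chi(u_j)=0$. So the epimorphism $(\pi,\chi)\colon G_0\to H\times\Z$ factors through $G$. It follows that $H$ and $K$ embed in $G$ as subgroups of infinite index, and that each $u_j$ has order exactly $N$ in $G$.

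\smallskip\noindent\emph{Generation.}
Let $L=\langle H,z_iKz_i^{-1}\rangle\leqslant G$. If $v_j\in Lz_i$, then $u_j\in L$, and so $v_{j+1}\in Lz_i$. Hence $v_{n+1}\in Lz_i$. The relator $r_i$ now gives $x=v_{n+1}xv_{n+1}^{-1}\in L$, and thus $L=G$. Every $g\in G$ has the form $hz_i$ with $h\in H$, so $\langle H,gKg^{-1}\rangle=G$.

\smallskip\noindent\emph{The relator $r_i$ centralizes $A_i$ in $G'$.}
If $p,q$ are involutions and $(pq)^N=1$, then $(pq)^mq(pq)^{-m}=(pq)^{2m}q=p$. Therefore, in $G'$,
\[
u_j^m(v_js_jv_j^{-1})u_j^{-m}=c_js_j=c_j^ms_jc_j^{-m},
\]
which means that $v_{j+1}$ commutes with $s_j$. If $v_j$ commutes with $s_1,\dots,s_{j-1}$, then so do $u_j$ and $v_{j+1}$. By induction, $v_{n+1}$ centralizes $A_i$. Since $x$ also centralizes $A_i$, so does $r_i$.

\smallskip\noindent\emph{The Betti number.}
Consider the cocycles $b\colon G_0\to\ell^2(G)$ that vanish on $K$. They are parametrized by $b(t)\in\ell^2(G)$, so they form a Hilbert module of dimension $1$ for the right action of $G$. Evaluation at any element of $G_0$ is a morphism of such modules.

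The vector $b(u_j^N)=(1+u_j+\dots+u_j^{N-1})b(u_j)$ is fixed by $u_j$, and the $u_j$-fixed vectors have dimension $1/N$. Hence the cocycles that factor through $G'$ have codimension at most $\sum_in_i/N_i$. For such a cocycle and $a\in A_i$, the equality $b(ar_i)=b(r_ia)$ gives $a\,b(r_i)=b(r_i)$, because $r_i$ acts trivially on $\ell^2(G)$. The $A_i$-fixed vectors have dimension $2^{-n_i}$.

By \eqref{eq:cost}, the module $Z$ of cocycles $G\to\ell^2(G)$ vanishing on $K$ therefore has dimension at least $1/2$. Since $K$ is infinite, the map sending $(b,\xi)\in Z\oplus\ell^2(G)$ to the cocycle $g\mapsto b(g)+g\xi-\xi$ is injective. Thus $\bb(G)\ge1/2$.

\smallskip\noindent\emph{Conclusion.}
By the theorem of Cheeger and Gromov \cite{CG}, a group with $\bb>0$ has no infinite amenable normal subgroup. So the amenable radical $R$ of $G$ is finite. It maps trivially to $H\times\Z$, which has no non-trivial finite normal subgroups. Replacing $G$ with $G/R$ therefore preserves all the properties above, multiplies $\bb$ by $|R|$, and removes all non-trivial finite normal subgroups.

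Finally, let $U$ and $V$ be the sets of infinite index subgroups containing $K$ and $H$, respectively. They are open and non-empty, and $N(U,V)=\emptyset$.
\end{proof}

\end{document}
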